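\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{mathpazo}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\bits}{\{0,1\}}
\newcommand{\Prob}[1]{\mathbb{P}\left(#1\right)}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\Yes}{\mathsf{Yes}}
\newcommand{\No}{\mathsf{No}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\Ppoly}{\mathsf{P/poly}}
\newcommand{\NPpoly}{\mathsf{NP/poly}}

\title{Efficient Algorithms Cannot Isolate Witnesses\\ Better Than Hashing}
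\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The witness isolation problem asks for an efficient way to prune a satisfiable Boolean circuit with $n$ inputs so that exactly one satisfying assignment survives. Valiant and Vazirani (1986) achieved this with probability $\Omega(1/n)$ by adding random linear equations. Dell, Kabanets, van Melkebeek and Watanabe (2013) showed that success probability above $2/3$ would give $\NP\subseteq\Ppoly$, and that order $1/n$ is optimal for a class of black-box procedures. This left open whether a procedure that reads the circuit can do substantially better than hashing.

We show that it cannot, under standard assumptions. For every $\eps>0$, isolation with probability $n^{-1+\eps}$ implies $\coNP\subseteq\NPpoly$, and so collapses the polynomial hierarchy. Under the nonuniform nondeterministic exponential time hypothesis, the best success probability is $\Theta(1/n)$. Both results allow the pruned circuit to be nondeterministic, and both extend to procedures that may leave several survivors.

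The proof adapts an exchangeability argument that Li and Schoenbach (2026) used against online algorithms for the binary perceptron. We build a circuit from a table of hard instances and make them satisfiable one at a time. An efficient procedure must match a \emph{suffix-blind baseline}, which judges the old solutions as if the new ones did not exist. A unique survivor, however, is as likely to use the newest instance as any other satisfiable instance in its row. A telescoping sum shows that these two facts are compatible only if isolation is rare.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

Search problems are often easier to handle when they have only one solution. Parallel processors that each compute one bit of a solution then agree with one another, and the parity of the number of solutions tells us whether there is one. The standard way to reach this situation is \emph{isolation}: discard solutions at random and hope that exactly one remains. Isolation underlies Toda's theorem~\cite{Tod91}, nonadaptive search-to-decision reductions~\cite{BCGL92} and parallel algorithms for matching~\cite{MVV87}. In this paper we ask how reliably it can be done for general $\NP$ search problems.

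\subsection{The witness isolation problem}

A \emph{pruning procedure} takes a circuit $C$ with $n$ inputs and produces, in randomized polynomial time, a circuit $C'$ all of whose solutions are solutions of $C$. It \emph{isolates} $C$ if $C'$ has exactly one solution. We want the probability of this event to be large for every satisfiable $C$.

Valiant and Vazirani~\cite{VV86} add $k$ random linear equations over $\mathbb F_2$ to $C$. If $C$ has about $2^k$ solutions, this isolates with constant probability. The number of solutions is not known, so they guess $k$, and the success probability drops to $\Omega(1/n)$.

The natural question is whether this loss is necessary. The guess ignores $C$ entirely, while a pruning procedure may inspect $C$ and tailor $C'$ to it. Moreover, isolating does not obviously require knowing the number of solutions, since $C'$ can examine a candidate solution before deciding whether to keep it. Any negative answer must be conditional: if $\NP\subseteq\Ppoly$, then a small circuit can find one solution and discard the rest.

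Dell, Kabanets, van Melkebeek and Watanabe~\cite{DKMW13} took up this question. They proved that success probability $2/3+1/\mathrm{poly}(n)$ implies $\NP\subseteq\Ppoly$, and that a natural class of black-box procedures cannot beat $O(1/n)$. For unrestricted procedures, they left open the range between $1/n$ and $2/3$. Later progress (see Section~\ref{sec:related}) reaches, to our knowledge, only order $1/\log n$. We address the remaining range.

\subsection{Main result}

\begin{theorem}[Informal version of Theorems~\ref{thm:main} and~\ref{thm:tight}]\label{thm:informal}
Unless the polynomial hierarchy collapses, no efficient procedure isolates with probability $n^{-1+\eps}$ for any $\eps>0$. If refuting $3$-CNF formulas requires nondeterministic circuits of exponential size, then the Valiant--Vazirani bound is optimal up to a constant factor.
\end{theorem}

Table~\ref{tab:results} lists the consequences of each success probability. Three aspects of the result deserve mention. First, it covers more than pruning. The new circuit may have extra variables and many solutions, provided that they all decode to a single solution of $C$. For this broader notion we obtain an equivalence: isolation with probability $n^{-1+\eps}$ is possible if and only if isolation with probability $1$ is possible. Second, the argument handles procedures that may leave up to $K$ survivors, and hashing is again optimal in the same sense (Theorem~\ref{thm:few}). Third, the collapse already follows from a procedure for $3$-CNF formulas with linearly many clauses.

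\begin{table}[ht]
\centering
\begin{tabular}{lll}
\toprule
Success probability & Consequence & Reference\\
\midrule
$2/3+1/\mathrm{poly}(n)$ & $\NP\subseteq\Ppoly$ & \cite{DKMW13}\\
$\omega(1/\log|C|)$ & $\NP\subseteq\Ppoly$ & see Section~\ref{sec:related}\\
$1/\mathrm{polylog}(n)$ & $\NP\subseteq\Ppoly$ & Theorem~\ref{thm:pruning}\\
$n^{-1/2+\eps}$ & $\NP$ has quasipolynomial-size circuits & Theorem~\ref{thm:pruning}\\
$n^{-1+\eps}$ & $\coNP\subseteq\NPpoly$ & Theorem~\ref{thm:main}\\
$\omega(1/n)$ & Hypothesis~\ref{hyp:neth} fails & Theorem~\ref{thm:tight}\\
$\Omega(1/n)$ & achievable & \cite{VV86}\\
\bottomrule
\end{tabular}
\caption{Pruning procedures for circuits $C$ with $n$ inputs and size $|C|$.}
\label{tab:results}
\end{table}

We do not know whether the bound $O(1/n)$ follows from $\coNP\not\subseteq\NPpoly$ alone. Under that assumption, a factor $n^{o(1)}$ remains undetermined.

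\subsection{Related work}\label{sec:related}

\paragraph{Limits of isolation.} Hemaspaandra, Naik, Ogihara and Selman~\cite{HNOS96} proved that the polynomial hierarchy collapses if a nondeterministic machine can always single out one satisfying assignment. Theorem~\ref{thm:main} extends this to randomized machines that succeed with probability only $n^{-1+\eps}$. Both~\cite{HNOS96} and~\cite{DKMW13} build on Ko's argument for selective sets~\cite{Ko83}. They combine two instances and use a known witness of one to learn about the other. We use known witnesses in the same way.

We also recall a 2026 preprint of Ben Daniel~\cite{BD26}, whose text we have not been able to check. As we remember it, it pools many instances into one circuit and derives $\NP\subseteq\Ppoly$ from any constant success probability, and even from probability of order $1/\log|C|$. We claim no novelty in that range, and our proofs do not depend on it.

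\paragraph{Black-box bounds.} The $O(1/n)$ bound of~\cite{DKMW13} reflects the fact that a filter chosen in advance cannot suit all $n$ possible scales for the number of solutions. Kawachi, Rossman and Watanabe~\cite{KRW17} proved black-box lower bounds for the related problem of finding a witness with nonadaptive queries. Such arguments do not apply once the procedure sees the circuit.

\paragraph{Isolated perceptron solutions.} Gong, Huang, Li and Sellke~\cite{GHLS26} bounded by a constant the probability that a stable algorithm finds an isolated solution of the binary perceptron. Li and Schoenbach~\cite{LS26} obtained an $o(1)$ bound for online algorithms. Their key step concerns the last $k$ columns of the input. Uniqueness of the completion and exchangeability of these columns bound a probability by $k$ times the increment of a monotone sequence. Summing over $k$ with weights $1/k$ then makes it small for some $k$. Our Lemmas~\ref{lem:exchange} and~\ref{lem:harmonic} are adaptations of that step, and we have also borrowed the comparison with a baseline. Two further ingredients are needed here. Our algorithms see their whole input, so monotonicity has to come from computational hardness. Also, one harmonic sum gains only a logarithm, so we chain together polynomially many.

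\paragraph{Instance compression.} Combining many instances into one and deriving $\coNP\subseteq\NPpoly$ is the method behind lower bounds for compression and sparsification~\cite{FS11,DvM14,Dru15}. Drucker~\cite{Dru15,Dru13} hides a challenge among sampled instances, and in~\cite{Dru13} uses long conjunctions to bound the success probability of SAT solvers. Our passage from distinguishers to worst-case circuits is the standard minimax argument~\cite{LY94}, used much as in~\cite{Dru15}.

\subsection{Roadmap}

Section~\ref{sec:prelim} fixes the model. Section~\ref{sec:overview} states the theorems, describes the construction, and derives Theorems~\ref{thm:main} and~\ref{thm:tight} from three lemmas. Section~\ref{sec:proofs} proves two of these lemmas and the remaining theorems. Appendix~\ref{sec:appendix} contains standard facts on hashing and games, and uses them to prove the third lemma.

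\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $\log$ for the binary logarithm and $\ln$ for the natural one. Circuits have gates of fan-in at most two, including constant gates. The size $|C|$ counts inputs and gates, and $\Sol(C)$ is the set of inputs that $C$ accepts. We fix an encoding of circuits in which the value of each constant gate occupies one bit. A nondeterministic circuit has additional \emph{guess} inputs, and accepts if some setting of them makes it output $1$. The inclusion $\coNP\subseteq\NPpoly$ collapses the polynomial hierarchy to its third level~\cite{Yap83}.

\subsection{Definitions}

\begin{definition}[Selectors]\label{def:selector}
A \emph{selector} with exponent $a\ge1$ is a family of circuits $D_{n,s}(C,\rho,x,y)$ of size at most $s^a$, for $s\ge2$. Here $C$ describes a circuit with $n$ inputs and size $s$, the \emph{seed} $\rho$ is a uniformly random string, $x\in\bits^n$, and $y$ is a guess. The set of \emph{survivors} is
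\begin{equation}
Z(C,\rho):=\{x\in\Sol(C): D_{n,s}(C,\rho,x,y)=1\text{ for some }y\}.
\end{equation}
The selector \emph{isolates} $C$ if $|Z(C,\rho)|=1$, and \emph{$K$-isolates} $C$ if $1\le|Z(C,\rho)|\le K$. It is \emph{guess-free} if it has no input $y$.
\end{definition}

A pruning procedure, uniform or not, gives a guess-free selector: compute $C'$ from $(C,\rho)$ and evaluate it at $x$. More generally, suppose that a procedure outputs a circuit $C'$ on other variables, with an efficient decoding map $\gamma:\Sol(C')\to\Sol(C)$. It gives the selector that accepts when $C'(y)=1$ and $\gamma(y)=x$. This selector isolates $C$ whenever $C'$ has exactly one solution.

\begin{definition}[Verifiers]\label{def:verifier}
A \emph{verifier} is a circuit $U(\psi,w)$ with an instance $\psi$ and a witness $w\in\bits^m$ as inputs. Its \emph{hashed version} $V$ has instances $\varphi=(\psi,A,z)$, where $A\in\mathbb F_2^{(m+1)\times m}$ and $z\in\mathbb F_2^{m+1}$, and it accepts $(\varphi,w)$ if $U(\psi,w)=1$ and $Aw=z$. We write $\ell$ for the length of $\varphi$, so $\ell\ge m$. Let $\Yes$ be the set of $\varphi$ with exactly one witness, and $\No$ the set of $\varphi$ with none.
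\end{definition}

All our verifiers accept some input, so $\Yes$ and $\No$ are both nonempty. The main example is $3$-SAT on $m$ variables, with a formula given by the indicator vector of its clauses. In that case $\ell$ and $|V|$ are $O(m^3)$.

Our sharpest bound uses a nonuniform, nondeterministic form of the exponential time hypothesis (compare~\cite{IP01,CGIMPS16}).

\begin{hypothesis}\label{hyp:neth}
There is $\delta\in(0,1]$ such that, for infinitely many $m$, no nondeterministic circuit of size $2^{\delta m}$ accepts exactly the unsatisfiable $3$-CNF formulas on $m$ variables.
\end{hypothesis}

\section{Main result and technical overview}\label{sec:overview}

\begin{theorem}[Isolation]\label{thm:main}
Fix $\eps\in(0,1)$. The following are equivalent.
\begin{enumerate}
\item Some selector isolates every sufficiently large satisfiable circuit $C$ with probability at least $|C|^{-1+\eps}$.
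\item Some selector isolates every satisfiable circuit with probability $1$.
\item $\coNP\subseteq\NPpoly$.
\end{enumerate}
\end{theorem}

Since $|C|\ge n$, success probability $n^{-1+\eps}$ implies the first statement. So does the same guarantee for $3$-CNF formulas with $n$ variables and $O(n)$ clauses. Indeed, introducing a variable for each gate turns $C$ into such a formula on $|C|$ variables, and the solutions correspond under an efficiently computable bijection.

\begin{theorem}[Optimality up to a constant]\label{thm:tight}
Assume Hypothesis~\ref{hyp:neth}, and fix a selector with exponent $a$. For infinitely many $n$, there is a satisfiable circuit with $n$ inputs and size at most $n^2$ that it isolates with probability less than $64a/(\delta n)$.
\end{theorem}

Hashing $K$-isolates with probability $\Omega(\log(4K)/n)$ for $K\le2^n$ (Lemma~\ref{lem:hash}). The next theorem gives the corresponding limits.

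\begin{theorem}[Several survivors]\label{thm:few}
Let $K=K(|C|)\ge1$ be any function of the circuit size, and fix a selector with exponent $a$.
\begin{enumerate}
\item If, for some $\eps\in(0,1)$, it $K$-isolates every sufficiently large satisfiable $C$ with probability at least $|C|^{-1+\eps}\log(4K)$, then $\coNP\subseteq\NPpoly$.
\item Under Hypothesis~\ref{hyp:neth}, for infinitely many $n$ there is a satisfiable circuit with $n$ inputs and size at most $n^2$ that it $K$-isolates with probability less than $144a\log(4K)/(\delta n)$.
\end{enumerate}
\end{theorem}

For ordinary pruning procedures, larger success probabilities give deterministic circuits for SAT.

\begin{theorem}[Pruning procedures]\label{thm:pruning}
Suppose that, for all large $n$, a guess-free selector isolates every satisfiable circuit with $n$ inputs with probability at least $p(n)$.
\begin{enumerate}
\item If $p(n)=(\log n)^{-d}$ for a constant $d\ge1$, then $\NP\subseteq\Ppoly$.
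\item If $p(n)=n^{-1/2+\eps}$ for a constant $\eps\in(0,1/2)$, then every language in $\NP$ has circuits of size $2^{(\log N)^{O(1)}}$ on inputs of length $N$.
\end{enumerate}
\end{theorem}

\subsection{High-level proof strategy}

Consider the disjunction of $B$ instances, of which $k$ have a unique witness and the rest have none. Suppose that the selector cannot tell the two kinds apart. When we pass from $k-1$ satisfiable instances to $k$, it has no way to react, so the old solutions are as likely to contain a survivor as they were before.

Now suppose that it isolates with probability $p$. The $k$ satisfiable instances are exchangeable, so with probability at least $p/k$ the only survivor is the new solution. The probability of having some survivor therefore rises by about $p/k$ at this step. It can rise by at most $1$ in total, which gives $p=O(1/\log B)$.

To reach $p\approx1/n$ in this way we would need exponentially many instances. Instead we take the conjunction of $t$ such disjunctions. The number of solutions then ranges from $1$ to $B^t$, although there are only $tB$ instances. We fill the disjunctions one after another. Their harmonic sums add up, while the total rise is still at most $1$, so $p=O(1/(t\log B))$.

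The price is that there are now exponentially many old solutions, and we cannot check in polynomial time whether one of them survives. We can, however, guess a survivor. This suffices because the argument needs only a one-sided comparison. It fails only if an old survivor is \emph{more} likely when the new instance is unsatisfiable. In that case old survivors are evidence of unsatisfiability, and we can turn this evidence into short refutations.

\subsection{Selectors must match a suffix-blind baseline}

Fix a selector, a hashed verifier $V$, an integer $t\ge1$ and a power of two $B\ge2$. We identify $[B]$ with $\bits^{\log B}$.

\begin{definition}[Table circuits]\label{def:table}
A \emph{table} $\Phi$ assigns an instance $\Phi_{i,j}\in\bits^\ell$ to each cell $(i,j)\in[t]\times[B]$. The circuit $C_\Phi$ has inputs $(b_i,w_i)_{i\in[t]}$, with $b_i\in[B]$ and $w_i\in\bits^m$. It accepts if $V(\Phi_{i,b_i},w_i)=1$ for every $i$.
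\end{definition}

We store $\Phi$ in constant gates and look up its entries with multiplexers. All table circuits then have the same number of inputs $n$ and the same size $\sigma$, where
\begin{equation}\label{eq:size}
n=t(m+\log B),\qquad tB\ell\le\sigma\le O\bigl(t(B\ell+|V|)\bigr).
\end{equation}
Their descriptions differ only in the bits that store $\Phi$. If $b\in[B]^t$ and every $\Phi_{i,b_i}$ lies in $\Yes$, let $x(b)\in\Sol(C_\Phi)$ be the solution formed by $b$ and the $t$ unique witnesses.

\begin{definition}[Filling process]\label{def:process}
Let $\cY$ and $\cN$ be distributions on $\Yes$ and $\No$. Independently draw instances $\varphi_c^+\sim\cY$ and $\varphi_c^-\sim\cN$ for every cell $c$, a uniformly random order on the cells of each row, and a seed $\rho$.

At time $0$, the first cell of each row in its order is \emph{live}. The other $T:=t(B-1)$ cells become live one per step, row by row, each row in its order. The table $\Phi^u$ at time $u$ has $\varphi_c^+$ in each live cell $c$ and $\varphi_c^-$ in each other cell. Let $R_u$ be the set of $b\in[B]^t$ for which all cells $(i,b_i)$ are live at time $u$.
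\end{definition}

The solutions of $C_{\Phi^u}$ are exactly the points $x(b)$ with $b\in R_u$. The sets $R_u$ are nonempty and increasing, and $x(b)$ does not change once $b$ has entered $R_u$. Let $k_u$ be the number of live cells, after step $u$, in the row changed at that step. Both $k_u$ and $W_u:=|R_u|$ are deterministic, and
\begin{equation}\label{eq:weights}
W_0=1,\qquad W_T=B^t,\qquad \frac{W_{u-1}}{W_u}=1-\frac1{k_u},\qquad H:=\sum_{u=1}^T\frac1{k_u}=t\sum_{k=2}^B\frac1k.
\end{equation}

\begin{definition}[Suffix-blind baseline]\label{def:baseline}
For $0\le r\le u\le T$, let
\begin{equation}
F(r,u):=\Prob{x(b)\in Z(C_{\Phi^u},\rho)\text{ for some }b\in R_r}.
\end{equation}
The \emph{suffix-blind baseline} judges the solutions indexed by $R_r$ by running the selector on $\Phi^r$, ignoring all later steps. It keeps one of them with probability $F(r,r)$.
\end{definition}

A gap between the selector and its baseline can be detected by functions of the following kind.

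\begin{definition}[Tests]\label{def:test}
A \emph{test} $g$ is specified by a cell $c$, instances for all other cells, a seed $\rho$, and sets $L_1,\dots,L_t\subseteq[B]$. We require that for $j\in L_i$, the cell $(i,j)$ differs from $c$ and holds an instance in $\Yes$. On input $\varphi\in\bits^\ell$, the test places $\varphi$ in cell $c$ to complete a table $\Phi$. It accepts if $x(b)\in Z(C_\Phi,\rho)$ for some $b\in L_1\times\dots\times L_t$.

There are finitely many tests. Their best \emph{advantage} on $(\cY,\cN)$ is
\begin{equation}
\eta(\cY,\cN):=\max_g\Bigl(\mathbb P_{\varphi\sim\cN}\bigl(g(\varphi)=1\bigr)-\mathbb P_{\varphi\sim\cY}\bigl(g(\varphi)=1\bigr)\Bigr).
\end{equation}
\end{definition}

Each test has a nondeterministic circuit of size $O(\sigma^a)$. The circuit guesses $b$ and $y$, checks that $b_i\in L_i$ for all $i$, looks up the hard-wired witnesses to form $x(b)$, and evaluates the selector. The checks and lookups take $O(tBm)=O(\sigma)$ gates. No witness for $\varphi$ is ever needed.

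Lemma~\ref{lem:baseline} shows that $F(r,u)\ge F(r,r)-(u-r)\,\eta(\cY,\cN)$. Thus the selector does almost as well as its baseline unless some test has a noticeable advantage. The next lemma, proved in Appendix~\ref{sec:refute}, says what happens if such a test exists for every pair of distributions.

\begin{lemma}[Tests give refutations]\label{lem:refute}
Let $V$ be the hashed version of $U$, and suppose that $\eta(\cY,\cN)\ge1/T$ for all $\cY$ and $\cN$. Then the predicate ``$\psi$ has no witness under $U$'' is an AND of thresholds of $O(\sigma^3)$ tests in total, each applied to $(\psi,A,z)$ for a fixed pair $(A,z)$. In particular, it has a nondeterministic circuit of size $O(\sigma^{a+3})$.
\end{lemma}

\subsection{No selector that matches the baseline can isolate often}

Suppose that the selector isolates every satisfiable table circuit with probability at least $p$. At time $u$, it sees the table but not the order in which the cells became live. A unique survivor therefore uses the newest cell with probability $1/k_u$, and then no old solution survives. Together with the comparison to the baseline, and writing $\eta=\eta(\cY,\cN)$, this gives
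\[
F(u-1,u-1)-\eta\;\le\;F(u-1,u)\;\le\;F(u,u)-\frac p{k_u}.
\]
The outer terms telescope. Lemma~\ref{lem:harmonic} records the outcome:
\begin{equation}\label{eq:outcome}
pH\ge2\quad\Longrightarrow\quad\eta(\cY,\cN)\ge1/T\ \text{ for all }\cY\text{ and }\cN.
\end{equation}

\subsection{Putting it all together}\label{sec:together}

In both proofs $U$ is the verifier for $3$-SAT on $m$ variables. By~\eqref{eq:size}, we have $\sigma\le c_0tBm^3$ for an absolute constant $c_0\ge1$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The second statement implies the first. The third implies the second, because ``no solution of $C$ precedes $x$ lexicographically'' is a $\coNP$ predicate. If it has nondeterministic circuits of polynomial size, these form a selector that keeps exactly the first solution.

Assume the first statement. Take $B=2$, so that $H=t/2$, and let $t:=\lceil(16c_0m^3)^{1/\eps}\rceil$. For large $m$, every satisfiable table circuit is isolated with probability at least $p:=\sigma^{-1+\eps}$, and
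\begin{equation}\label{eq:poly}
pt\;\ge\;t\,(2c_0tm^3)^{-1+\eps}\;\ge\;\frac{t^\eps}{2c_0m^3}\;\ge\;8.
\end{equation}
Hence $pH\ge2$. By~\eqref{eq:outcome} and Lemma~\ref{lem:refute}, the unsatisfiable $3$-CNF formulas on $m$ variables are recognized by a nondeterministic circuit of size $O(\sigma^{a+3})=m^{O(a/\eps)}$. This problem is $\coNP$-complete, so $\coNP\subseteq\NPpoly$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
Let $\beta:=\delta/(16a)\le1/16$, and take $B:=2^{\lceil\beta m\rceil}$ and $t:=B^2$. For large $m$,
\begin{equation}\label{eq:exp}
n\le1.1\,tm,\qquad \sigma\le c_0B^3m^3\le n^2,\qquad H\ge t(\ln B-1)\ge0.6\,\beta tm.
\end{equation}
Suppose that every satisfiable table circuit is isolated with probability at least $p:=4/(\beta n)=64a/(\delta n)$. Then $pH\ge2.4/1.1>2$. By~\eqref{eq:outcome} and Lemma~\ref{lem:refute}, unsatisfiability on $m$ variables has a nondeterministic circuit of size
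\[
O(\sigma^{a+3})\le2^{3\beta(a+3)m}\,m^{O(a)}\le2^{3\delta m/4}\,m^{O(a)},
\]
where we used $a+3\le4a$. This is below $2^{\delta m}$ for large $m$. So for each large $m$ provided by Hypothesis~\ref{hyp:neth}, some satisfiable table circuit is isolated with probability less than $p$. Since $n\to\infty$ with $m$, the theorem follows.
\end{proof}

\section{Main proofs}\label{sec:proofs}

Until the proof of Theorem~\ref{thm:few}, we fix arbitrary distributions $\cY$ and $\cN$ and write $\eta=\eta(\cY,\cN)$.

\subsection{Selectors must match a suffix-blind baseline}

\begin{lemma}\label{lem:baseline}
For $0\le r\le u\le T$, we have $F(r,u)\ge F(r,r)-(u-r)\eta$.
\end{lemma}

\begin{proof}
It suffices to show that $F(r,v-1)-F(r,v)\le\eta$ for each $v$ with $r<v\le u$. Condition on the orders of the rows. They determine the cell $c$ that becomes live at step $v$, and the set $L_i$ of positions in row $i$ that are live at time $r$. Condition also on $\rho$ and on the instances drawn for all cells other than $c$.

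The tables $\Phi^{v-1}$ and $\Phi^v$ agree outside $c$. Their common entries, with $c$, $\rho$ and $L_1,\dots,L_t$, specify a test $g$. Indeed, each cell that is live at time $r$ differs from $c$ and holds an instance in $\Yes$.

We have $R_r=L_1\times\dots\times L_t$. So the event defining $F(r,v-1)$ is $\{g(\varphi_c^-)=1\}$, and the event defining $F(r,v)$ is $\{g(\varphi_c^+)=1\}$. Under our conditioning, $\varphi_c^-$ and $\varphi_c^+$ still have laws $\cN$ and $\cY$. The conditional probabilities of the first and second events therefore differ by the advantage of $g$, which is at most $\eta$. Taking expectations completes the proof.
\end{proof}

\subsection{No selector that matches the baseline can isolate often}

We state the exchangeability step for general $K$, since we need it again in Section~\ref{sec:few}.

\begin{lemma}[Exchangeability]\label{lem:exchange}
Suppose that the selector $K$-isolates every satisfiable table circuit with probability at least $p$. If $0\le r\le u\le T$ and $KW_r\le W_u$, then
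\begin{equation}
F(r,u)\le F(u,u)-p\left(1-\frac{KW_r}{W_u}\right).
\end{equation}
\end{lemma}

\begin{proof}
Let $I:=\{b\in R_u:x(b)\in Z(C_{\Phi^u},\rho)\}$ index the survivors at time $u$. Then
\begin{equation}\label{eq:difference}
F(u,u)-F(r,u)=\Prob{I\ne\emptyset\text{ and }I\cap R_r=\emptyset}.
\end{equation}
The circuit $C_{\Phi^u}$ is satisfiable and independent of $\rho$, so $\Prob{1\le|I|\le K}\ge p$.

Let $\mathcal F$ record all the instances $\varphi_c^\pm$, the seed, and the unordered set of cells that are live at time $u$. It determines $\Phi^u$, $R_u$ and $I$. Given $\mathcal F$, the live cells of each row are in uniformly random order, independently across rows. So in each row, the cells that were live at time $r$ form a uniformly random subset, of a prescribed size, of those live at time $u$. Multiplying over the rows gives
\[
\Prob{b\in R_r\mid\mathcal F}=W_r/W_u\qquad\text{for every }b\in R_u.
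\]
On the event $1\le|I|\le K$, a union bound now gives $\Prob{I\cap R_r=\emptyset\mid\mathcal F}\ge1-KW_r/W_u$. The right-hand side of~\eqref{eq:difference} is therefore at least $p(1-KW_r/W_u)$.
\end{proof}

\begin{lemma}[Harmonic bound]\label{lem:harmonic}
If the selector isolates every satisfiable table circuit with probability at least $p$, then $pH\le1+T\eta$. In particular, \eqref{eq:outcome} holds.
\end{lemma}

\begin{proof}
Apply Lemmas~\ref{lem:baseline} and~\ref{lem:exchange} with $r=u-1$ and $K=1$. By~\eqref{eq:weights}, they give
\[
\frac p{k_u}\le F(u,u)-F(u-1,u)\le F(u,u)-F(u-1,u-1)+\eta.
\]
Summing over $u=1,\dots,T$ yields $pH\le F(T,T)-F(0,0)+T\eta\le1+T\eta$.
\end{proof}

\subsection{Several survivors}\label{sec:few}

With several survivors, undoing one step is unlikely to remove all of them. We therefore compare times at which the numbers of solutions differ by a factor of at least $2K$.

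\begin{lemma}\label{lem:checkpoints}
Suppose that the selector $K$-isolates every satisfiable table circuit with probability at least $p$, and that $pt\log B\ge8\log(4K)$. Then $\eta\ge1/T$.
\end{lemma}

\begin{proof}
Let $J:=\lfloor t\log B/\log(4K)\rfloor$. The quantity inside the floor is at least $8/p\ge8$, so $J\ge4/p$.

Set $u_0:=0$, and let $u_{j+1}$ be the first time $u$ with $W_u\ge2KW_{u_j}$. Each step at most doubles $W_u$, so $W_{u_{j+1}}\le4KW_{u_j}$. By induction, for $j<J$ we have $W_{u_j}\le(4K)^j\le W_T/(4K)$, and hence $u_{j+1}$ exists. Lemmas~\ref{lem:baseline} and~\ref{lem:exchange}, applied with $r=u_j$ and $u=u_{j+1}$, give
\[
\frac p2\le F(u_{j+1},u_{j+1})-F(u_j,u_j)+(u_{j+1}-u_j)\eta.
\]
Summing over $j<J$ gives $2\le pJ/2\le1+u_J\eta$. Thus $\eta\ge1/u_J\ge1/T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:few}]
All table circuits with given parameters have the same size, so they share one value of $K$. We repeat the proofs in Section~\ref{sec:together}, with Lemma~\ref{lem:checkpoints} in place of~\eqref{eq:outcome}. Only its hypothesis needs to be checked.

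For the first part, take $B=2$ and $t$ as in the proof of Theorem~\ref{thm:main}, and let $p:=\sigma^{-1+\eps}\log(4K)$. By~\eqref{eq:poly}, we have $pt\log B\ge8\log(4K)$.

For the second part, take $\beta$, $B$ and $t$ as in the proof of Theorem~\ref{thm:tight}, and let $p:=9\log(4K)/(\beta n)=144a\log(4K)/(\delta n)$. By~\eqref{eq:exp} and $\log B\ge\beta m$, we have $pt\log B\ge(9/1.1)\log(4K)\ge8\log(4K)$.
\end{proof}

\subsection{Pruning procedures}

For a guess-free selector, a test guesses only $b$. If $b$ is shorter than the original witness, then Lemma~\ref{lem:refute} reduces satisfiability to satisfiability with fewer inputs, and we can recurse.

\begin{proof}[Proof of Theorem~\ref{thm:pruning}]
For $s\ge m$, let $S(m,s)$ be the least size of a deterministic circuit that decides the satisfiability of circuits with at most $m$ inputs and size at most $s$. Exhaustive search gives $S(m,s)\le2^ms^{O(1)}$.

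Let $U$ be an evaluation circuit for this class, of size $s^{O(1)}$, and take $B=2$. Suppose that $m$ is large and that $t\le m$ satisfies
\begin{equation}\label{eq:tcondition}
t\cdot p\bigl(t(m+1)\bigr)\ge4.
\end{equation}
Then $\sigma=s^{O(1)}$ and $p(n)H\ge2$, so Lemma~\ref{lem:refute} applies by~\eqref{eq:outcome}. Each of its tests asks whether a circuit with the $t$ inputs $b_1,\dots,b_t$ and size $s^{O(1)}$ is satisfiable. That circuit is obtained by writing $\psi$ into constant gates. So there are constants $c\ge2$ and $m_0$ such that, whenever $m\ge m_0$ and $t\le m$ satisfies~\eqref{eq:tcondition},
\begin{equation}\label{eq:recursion}
S(m,s)\le s^c\,S(t,s^c).
\end{equation}

For the first part, take $t:=\lceil4\log^d(m(m+1))\rceil$. For large $m$ this is at most $m$ and satisfies~\eqref{eq:tcondition}. Apply~\eqref{eq:recursion} twice, stopping earlier if fewer than $m_0$ inputs remain. This leaves $O((\log\log m)^d)$ inputs and polynomial size, so exhaustive search gives $S(m,s)\le s^{O(1)}$.

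For the second part, take $t:=\lceil m^{1-\eps}\rceil$. The left-hand side of~\eqref{eq:tcondition} is $\Omega(m^{3\eps/2-\eps^2})$, which tends to infinity. After enlarging $m_0$, we may assume that~\eqref{eq:tcondition} holds and that $t\le m^{1-\eps/2}$ for all $m\ge m_0$. Then $j=O(\log\log m)$ applications of~\eqref{eq:recursion} leave fewer than $m_0$ inputs. Hence $S(m,s)\le s^{O(c^j)}=s^{(\log m)^{O(1)}}$.

Both conclusions follow because circuit satisfiability is $\NP$-complete.
\end{proof}

\section*{AI methodology}

This paper was written by an AI model, which took the argument of~\cite{LS26} as its starting point. References other than~\cite{LS26,GHLS26} are cited from memory, and the account of prior work may omit recent results. The only outside results needed for the four main theorems are the minimax theorem, Hoeffding's inequality and standard $\NP$-completeness facts.

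\appendix

\section{Additional proofs}\label{sec:appendix}

\subsection{Auxiliary facts}

The first fact is the analysis of Valiant and Vazirani, with its routine extension to several survivors.

\begin{lemma}[Hashing~\cite{VV86}]\label{lem:hash}
Let $S\subseteq\bits^m$ be nonempty. Let $X$ count the points of $S$ that satisfy $\max(k,0)$ independent, uniformly random affine equations over $\mathbb F_2$.
\begin{enumerate}
\item If $k$ is uniform in $\{2,\dots,m+1\}$, then $\Prob{X=1}\ge1/(8m)$.
\item If $K\ge16$, $\lambda:=\lfloor\log K\rfloor-2$, and $k$ is uniform in $\{-\lambda,\dots,m\}$, then $\Prob{1\le X\le K}\ge\lambda/(4(m+\lambda+1))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mu:=|S|2^{-k}$. For fixed $k\ge0$, distinct points survive pairwise independently, so $\mathbb EX=\mu$ and $\mathbb E[X(X-1)]\le\mu^2$.

In the first part, some admissible $k$ has $\mu\in[1/4,1/2]$. For that $k$ we have $\Prob{X=1}\ge\mathbb EX-\mathbb E[X(X-1)]\ge3/16$.

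In the second part, at least $\lambda$ admissible values of $k$ have $1\le\mu\le2^\lambda\le K/4$. If such a $k$ is negative, then $1\le X=|S|\le K$. Otherwise $\Prob{X\ge1}\ge\mu^2/(\mu^2+\mu)\ge1/2$ by Cauchy--Schwarz, while $\Prob{X>K}\le1/4$ by Markov's inequality.
\end{proof}

\begin{lemma}[Minimax and sampling~\cite{LY94}]\label{lem:minimax}
Let $\mathcal G$ be a finite family of Boolean functions on $\bits^\ell$, and let $\kappa>0$. Suppose that for all distributions $\cY$ on $\Yes$ and $\cN$ on $\No$, some $g\in\mathcal G$ satisfies $\mathbb E_{\cN}\,g-\mathbb E_{\cY}\,g\ge\kappa$. Let $M:=\lceil2(\ell+1)/\kappa^2\rceil$. Then there are $g_1,\dots,g_M\in\mathcal G$ and a number $\theta$ such that $\frac1M\sum_jg_j$ is greater than $\theta$ on $\No$ and less than $\theta$ on $\Yes$.
\end{lemma}

\begin{proof}
Consider the zero-sum game in which one player picks $g\in\mathcal G$, the other picks $(\varphi^-,\varphi^+)\in\No\times\Yes$, and the first player receives $g(\varphi^-)-g(\varphi^+)$. The expected payoff against a mixed strategy of the second player depends only on its two marginals. So the game has value at least $\kappa$.

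By the minimax theorem, there is a distribution on $\mathcal G$ whose mean $\bar g$ satisfies $\min_{\No}\bar g-\max_{\Yes}\bar g\ge\kappa$. Let $\theta$ be the midpoint of these two values, and draw $g_1,\dots,g_M$ independently from this distribution. By Hoeffding's inequality, the required inequality fails at a given instance with probability at most $e^{-M\kappa^2/2}\le e^{-(\ell+1)}$. A union bound over at most $2^\ell$ instances shows that some draw works for all of them.
\end{proof}

\subsection{Reduction from refutations to tests}\label{sec:refute}

\begin{proof}[Proof of Lemma~\ref{lem:refute}]
Apply Lemma~\ref{lem:minimax} to the family of all tests, with $\kappa=1/T$. We obtain a threshold $h$ of $O(\ell T^2)$ tests such that $h=1$ on $\No$ and $h=0$ on $\Yes$.

Next, draw $Q:=8m(\ell+1)$ independent systems of equations as in the first part of Lemma~\ref{lem:hash}. Pad each with zero rows to obtain a pair $(A_j,z_j)$. If $\psi$ has a witness, then the probability that no $(\psi,A_j,z_j)$ lies in $\Yes$ is at most
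\[
\left(1-\frac1{8m}\right)^Q\le e^{-(\ell+1)}.
\]
There are at most $2^\ell$ instances $\psi$, so we can fix the pairs in such a way that this never happens. Consider
\[
\bigwedge_{j=1}^Qh(\psi,A_j,z_j).
\]
If $\psi$ has no witness, then every argument lies in $\No$, and the conjunction is $1$. If $\psi$ has a witness, then some argument lies in $\Yes$, and the conjunction is $0$ whatever $h$ does on the others.

The number of tests is $O(m\ell^2T^2)$, which is $O(\sigma^3)$ because $m\le\sigma$ and $\ell T\le\sigma$ by~\eqref{eq:size}. Finally, replace each test by its nondeterministic circuit of size $O(\sigma^a)$, with its own guess inputs. Suitable guesses give every test its true value simultaneously, and other guesses can only change a $1$ to a $0$. The thresholds and the conjunction are monotone and have circuits of linear size. So we obtain a nondeterministic circuit of size $O(\sigma^{a+3})$ for the same predicate.
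\end{proof}

\begin{thebibliography}{CGIMPS16}
\small

\bibitem[BCGL92]{BCGL92}
S.~Ben-David, B.~Chor, O.~Goldreich and M.~Luby.
On the theory of average case complexity.
\emph{J. Comput. Syst. Sci.}, 44(2), 1992.

\bibitem[BD26]{BD26}
S.~Ben Daniel.
Constant-probability witness isolation implies $\NP\subseteq\Ppoly$.
Preprint, 2026. Recalled from memory; author, title and statement not verified.

\bibitem[CGIMPS16]{CGIMPS16}
M.~Carmosino, J.~Gao, R.~Impagliazzo, I.~Mihajlin, R.~Paturi and S.~Schneider.
Nondeterministic extensions of the strong exponential time hypothesis and consequences for non-reducibility.
In \emph{ITCS}, 2016.

\bibitem[DKMW13]{DKMW13}
H.~Dell, V.~Kabanets, D.~van Melkebeek and O.~Watanabe.
Is Valiant--Vazirani's isolation probability improvable?
\emph{Computational Complexity}, 22(2), 2013.

\bibitem[Dru13]{Dru13}
A.~Drucker.
Nondeterministic direct product reductions and the success probability of SAT solvers.
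In \emph{FOCS}, 2013.

\bibitem[Dru15]{Dru15}
A.~Drucker.
New limits to classical and quantum instance compression.
\emph{SIAM J. Comput.}, 44(5), 2015.

\bibitem[DvM14]{DvM14}
H.~Dell and D.~van Melkebeek.
Satisfiability allows no nontrivial sparsification unless the polynomial-time hierarchy collapses.
\emph{J. ACM}, 61(4), 2014.

\bibitem[FS11]{FS11}
L.~Fortnow and R.~Santhanam.
Infeasibility of instance compression and succinct PCPs for NP.
\emph{J. Comput. Syst. Sci.}, 77(1), 2011.

\bibitem[GHLS26]{GHLS26}
S.~Gong, B.~Huang, S.~Li and M.~Sellke.
Stable algorithms cannot reliably find isolated perceptron solutions.
In \emph{FOCS}, 2026. arXiv:2604.00328.

\bibitem[HNOS96]{HNOS96}
L.~Hemaspaandra, A.~Naik, M.~Ogihara and A.~Selman.
Computing solutions uniquely collapses the polynomial hierarchy.
\emph{SIAM J. Comput.}, 25(4), 1996.

\bibitem[IP01]{IP01}
R.~Impagliazzo and R.~Paturi.
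On the complexity of $k$-SAT.
\emph{J. Comput. Syst. Sci.}, 62(2), 2001.

\bibitem[Ko83]{Ko83}
K.-I.~Ko.
On self-reducibility and weak P-selectivity.
\emph{J. Comput. Syst. Sci.}, 26(2), 1983.

\bibitem[KRW17]{KRW17}
A.~Kawachi, B.~Rossman and O.~Watanabe.
The query complexity of witness finding.
\emph{Theory Comput. Syst.}, 61(2), 2017.

\bibitem[LS26]{LS26}
S.~Li and G.~Schoenbach.
Online algorithms cannot find isolated perceptron solutions.
arXiv:2611.03397, 2026.

\bibitem[LY94]{LY94}
R.~Lipton and N.~Young.
Simple strategies for large zero-sum games with applications to complexity theory.
In \emph{STOC}, 1994.

\bibitem[MVV87]{MVV87}
K.~Mulmuley, U.~Vazirani and V.~Vazirani.
Matching is as easy as matrix inversion.
\emph{Combinatorica}, 7(1), 1987.

\bibitem[Tod91]{Tod91}
S.~Toda.
PP is as hard as the polynomial-time hierarchy.
\emph{SIAM J. Comput.}, 20(5), 1991.

\bibitem[VV86]{VV86}
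L.~Valiant and V.~Vazirani.
NP is as easy as detecting unique solutions.
\emph{Theoret. Comput. Sci.}, 47, 1986.

\bibitem[Yap83]{Yap83}
C.-K.~Yap.
Some consequences of non-uniform conditions on uniform classes.
\emph{Theoret. Comput. Sci.}, 26, 1983.

\end{thebibliography}

\end{document}
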